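\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ghat}{\widehat{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathsf N}
\newcommand{\E}{\mathcal E}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Ground states of affine Toda field theories]{Ground states of affine Toda field theories, the $Q\wt Q$-system, and affine opers}
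\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the ground state energy on a circle of the affine Toda field theory with imaginary coupling, for every simply-laced simple Lie algebra of rank at least two, every $0<\beta^2<1/2$ and every value of the mass parameter. It is given by a system of Bethe Ansatz equations, or equivalently by the non-linear integral equation predicted by Zinn-Justin. As a consequence we obtain the vacuum energy density predicted by Destri--de~Vega and Fateev, which is the pressure of the Coulomb gas whose charges are the affine simple roots. In type $A$ we also prove Fateev's closed formula for the mass scale. The proof glues two quantum KdV systems by the universal $R$-matrix, and identifies each with a family of affine opers by means of the $Q\wt Q$-system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

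\section{Introduction}

This paper computes the ground state energy of the quantum field theories from which the quantum KdV Hamiltonians originate. They are the {\em affine Toda field theories} with imaginary coupling. If $\g$ is a simple Lie algebra and $\al_0,\dots,\al_n$ are the simple roots of $\ghat$, the Euclidean Lagrangian is
\begin{equation}\label{lagr}
\tfrac12(\partial\Phi)^2-\mu\sum_{i=0}^n :\!e^{i\sqrt{4\pi}\,\beta(\al_i,\Phi)}\!: .
\end{equation}
Expanding in $\mu$ gives a classical Coulomb gas with vector charges $\al_0,\dots,\al_n$. The ground state energy on a circle is the free energy of this gas on a cylinder.

The local quantum $\ghat$-KdV Hamiltonians were constructed in \cite{FF1} as integrals of motion of \eqref{lagr}, and this is a main reason for studying their spectra. Following \cite{DT,BLZ4}, Feigin and Frenkel \cite{FF2} conjectured that the spectra are described by affine opers. Masoero, Raimondo and Valeri \cite{MRV} attached solutions of the $Q\wt Q$-system to such opers. Frenkel and Hernandez \cite{FH2} then showed that the same system holds universally for the Borel subalgebra of $U_q(\ghat)$. All these works concern the conformal point $\mu=0$.

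For $\mu>0$ there are precise predictions. In the sine-Gordon model the finite volume energy was expressed through a non-linear integral equation \cite{KBP,DV2}, and the mass scale was found in \cite{Za}. For simply-laced $\g$ the integral equation is due to Zinn-Justin \cite{ZJ}. The vacuum energy density and the mass scale are due to Destri and de~Vega \cite{DV1} and Fateev \cite{Fa}. The same equations arise from classical Toda equations \cite{LZ,AD,IL}. These derivations start from a lattice model, a conjectured $S$-matrix or a classical equation, and assume that the result describes \eqref{lagr}. For rigorous results of this kind at the free fermion point of the sine-Gordon model, see \cite{BMW}. In higher rank there is an additional obstacle: the potential in \eqref{lagr} is complex, so the Hamiltonian is not self-adjoint.

We prove the predicted formula for the energy, starting from the Hamiltonian, for all simply-laced $\g$ of rank at least two, all $0<\beta^2<1/2$ and all $\mu>0$ (Theorem \ref{main}). The route is
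$$
\boxed{\begin{matrix}\text{Toda}\\ \text{ground state}\end{matrix}}\to
\boxed{\begin{matrix}\text{two KdV systems}\\ \text{with sources}\end{matrix}}\to
\boxed{\begin{matrix}\text{perturbed}\\ \text{affine opers}\end{matrix}}\to
\boxed{\begin{matrix}\text{real Bethe}\\ \text{roots}\end{matrix}}
$$
and we now describe the three arrows.

Quantize the theory on two light-like segments. The evolution over one period is then the universal $R$-matrix, evaluated on the left and right screening charges. So the right-moving field is an ``impurity'' for the left-moving one, that is, a module over a Borel subalgebra. We show that the response of the KdV vacuum to {\em any} impurity is given by one power series $F$. It expresses the positive modes of $\log Q_i(x)$ through the negative ones.

To find $F$ we use finite-dimensional impurities. Highest weight vectors show that $F$ is holomorphic when the momentum has dominant real part, and lowest weight vectors give a second series for the opposite chamber. The $Q\wt Q$-system relates the two. This is a Riemann--Hilbert problem, and a family of formally perturbed affine opers solves it as well. We prove that the two solutions agree.

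Finally, we show that the spectral determinants of the opers have real zeros with the vacuum quantum numbers. This identifies the Taylor series of the energy in $\mu$. A Perron--Frobenius argument, in a cone of positive operators, extends the result to all $\mu$.

Several ideas come from earlier work. Transfer matrices built from both chiral fields were introduced in \cite{BLZ5}. Light-cone evolution on a lattice was derived from the universal $R$-matrix in \cite{MT}. Analyticity in the momentum was used in \cite{BLZ4} to identify the $\mathfrak{sl}_2$ vacuum eigenvalue without sources. The energy as an interaction of two clusters of roots appears in \cite{Lu}, and real solutions of the rank one Bethe equations were studied in \cite{Av,CM}. Other borrowings are credited where they occur.

We do not treat non-simply laced $\g$, excited states, or $\beta^2\ge1/2$. In types $D$ and $E$ we fix the mass scale by one convergent integral, but do not evaluate it in closed form.

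Section \ref{back} collects background material, and Section \ref{state} defines the Hamiltonian and states the theorem. Section \ref{bethe} studies the Bethe Ansatz equations. The KdV system with an impurity is treated in Section \ref{kdv} and the opers in Section \ref{opers}. The proof is completed in Section \ref{end}.

\section{Background on quantum affine algebras and vertex operators}\label{back}

\subsection{Notation}
Let $\g$ be simple and simply-laced of rank $n\ge2$. It has simple roots $\al_i$ and fundamental weights $\omega_i$ $(i\in I)$, Cartan matrix $C$, Coxeter number $h$ and longest Weyl group element $w_0$, with $w_0\omega_i=-\omega_{i^*}$. We identify $\h$ and $\h^*$ so that $(\al_i,\al_i)=2$. Let $\al_0$ be minus the highest root, so that $\sum_{i=0}^na_i\al_i=0$ with the Kac labels $a_i$.

Write $i\sim j$ for adjacent nodes of $I$, and choose signs $o(i)=\pm1$ that alternate along edges. Put $C(z)=C+(z+z^{-1}-2)\,\mathrm{Id}$, and let $\langle\,,\rangle$ be the standard bilinear form on $\C^I$. A {\em Perron vector} is a positive eigenvector of $C$; its eigenvalue is $2-2\cos(\pi/h)$. Throughout,
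$$
0<\beta^2<\tfrac12,\qquad q=e^{\pi i\beta^2},\qquad \xi=\frac{\beta^2}{1-\beta^2},\qquad \rho=\frac{1+\xi}{h}<1 .
$$
For a momentum $\nu\in\h$ put $\zeta^\la=e^{-2\pi i(\nu,\la)}$. We call $\beta$ {\em generic} if $q$ is transcendental and $\beta$ avoids a further countable set specified in Lemma \ref{wkb}. We call a real $\nu$ generic if the $\zeta^{\omega_i}$ are algebraically independent over $\mathbb Q(q)$. The algebraic statements below assume both.

\subsection{Transfer matrices}
We use $U_q(\ghat)$ at level zero, with $\Delta e_i=e_i\otimes1+k_i\otimes e_i$ and $\Delta f_i=f_i\otimes k_i^{-1}+1\otimes f_i$. Let $U^+$ and $U^-$ be generated by the $e_i$ and by the $f_i$, $0\le i\le n$. The universal $R$-matrix acts on vectors of weights $\la,\la'$ as
$$
R=\bar R\,q^{-(\la,\la')},\qquad \bar R=1-(q-q^{-1})\textstyle\sum_i e_i\otimes f_i+\cdots .
$$
Let $M$ and $W$ be weight modules over $U^+$ and $U^-$. We multiply the action of each $e_i$ on $M$ by a formal variable $g$ and put $\ep=g^h$. For a finite-dimensional $U_q(\ghat)$-module $V$, define on the weight zero part of $M\otimes W$
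\begin{equation}\label{TK}
T_V=\Tr_V\big(\zeta_V\,R_{VW}^{-1}R_{MV}\big),\qquad \mathsf K=R_{MW}\,\zeta_M^{-1}.
\end{equation}
These operators commute, by the Yang--Baxter equation. We may shift all weights of $M$ or $W$ by a constant; this only changes the twist $\zeta$.

Let $V_i(x)$ be the fundamental modules, with $f_0$ acting proportionally to $x$. We index the $q$-characters of \cite{FR} so that
$$
\chi_q(V_i(x))=Y_{i,x/q}(1+A_{i,x}^{-1}+\cdots),\qquad A_{i,x}=Y_{i,x/q}Y_{i,xq}\prod_{j\sim i}Y_{j,x}^{-1}.
$$
We consider formal series
$$
Q_i(x)=\exp\Big(-\sum_{k\ne0}H_{i,k}\frac{x^k}{|k|}\Big),\qquad H_k=(H_{i,k})_{i\in I},
$$
and call the $H_k$ their {\em modes}. Let $\chi_V[Q;\zeta]$ be the result of substituting $Y_{i,x}=\zeta^{\omega_i}Q_i(x/q)/Q_i(xq)$ in $\chi_q(V)$. We use three known facts.

\smallskip
(F1) For each $i$, $\chi_q(V)$ is a polynomial in the $Y_{j,x}^{\pm1}$ with $j\neq i$ and the $Y_{i,x/q}(1+A_{i,x}^{-1})$ \cite{FR,FM}.

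(F2) Let $\omega$ be the involution $e_i\leftrightarrow f_i$, $k_i\mapsto k_i^{-1}$, and let $V^\flat$ be the dual of $V^\omega$ with respect to the inverse antipode. Then $\chi_q(V^\flat)$ is obtained from $\chi_q(V)$ by $Y_{i,x}\mapsto Y^{-1}_{i^*,c_\flat/x}$, for a constant $c_\flat$ \cite{CP,FM,H}.

(F3) Let $W=V_{i_1}(z_1)\otimes\dots\otimes V_{i_N}(z_N)$, shifted so that its highest vector has weight zero. Let $Q^W$ have only negative modes, given by
\begin{equation}\label{top}
\big(C(q^k)H_{-k}\big)_i=-q^{-k}\sum_{a:\,i_a=i}z_a^k .
\end{equation}
For trivial $M$ we have $T_V=\chi_V[Q^W;\zeta]$ \cite{FR}. If $M$ is also a shifted tensor product of fundamental modules, then $T_V=\chi_V[Q^WQ^M\mathcal Q;\zeta]$. Here $Q^M$ is a scalar series in $\ep x$, and the $\mathcal Q_i$ are commuting operator polynomials with $\mathcal Q_i(0)=1$ \cite[Theorems 5.9 and 5.11]{FH1}. The same holds with the lowest vector of $W$ and the twist $w_0\zeta$, by applying $\omega$.
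\smallskip

The twist in \cite{FH1} is formal. The coefficients of $\mathcal Q$ are determined recursively by the $T_V$ and so are rational in it. Hence it may be specialized.

\subsection{The $Q\wt Q$-system}
Put $u=e^{\pi i(\nu,\al_i)}$. The $Q\wt Q$-system of \cite{MRV,FH2} is
\begin{equation}\label{QQ}
u\,Q_i(qx)\wt Q_i(x/q)-u^{-1}Q_i(x/q)\wt Q_i(qx)=\mathrm{const}\cdot\prod_{j\sim i}Q_j(x).
\end{equation}
Up to a constant, $\wt Q_i/Q_i$ is obtained from $\prod_{j\sim i}Q_j(x)/(Q_i(qx)Q_i(x/q))$ by multiplying the coefficient of $x^k$ by
$$
r_k=\frac{u-u^{-1}}{uq^{-k}-u^{-1}q^k},\qquad r_0=1 .
$$
Eliminating $\wt Q_i$ from two shifts of \eqref{QQ} gives
\begin{equation}\label{TQ}
u^{-1}Q_i(x/q^2)\prod_{j\sim i}Q_j(qx)+u\,Q_i(q^2x)\prod_{j\sim i}Q_j(x/q)=Q_i(x)\,\mathcal T_i(x),
\end{equation}
where $\mathcal T_i$ is bilinear in $Q_i,\wt Q_i$ and invariant under $(Q_i,u)\leftrightarrow(\wt Q_i,u^{-1})$. Replacing $(Q_i,\nu)$ by $(\wt Q_i,s_i\nu)$ is a {\em reflection}. Let $\mathbf R_\nu$ be the composition of reflections along a fixed reduced word for $w_0$.

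\begin{lem}\label{refl}
We have $\chi_V[\mathbf R_\nu Q;w_0\zeta]=\chi_V[Q;\zeta]$. The Taylor coefficients of $\mathbf R_\nu$ are holomorphic near $\nu=0$, and $\mathbf R_0$ is the identity. Its linear parts $\mathbf R^{(k)}$ on the modes satisfy
$$
\langle \mathbf R^{(k)}v,C(q^k)\mathbf R^{(-k)}v'\rangle=\langle v,C(q^k)v'\rangle .
$$
\end{lem}

\begin{proof}
The first claim follows from (F1) and \eqref{TQ}, and the second from the formula for $r_k$. To first order a reflection subtracts $r_k(C(q^k)H_k)_i$ from $H_{i,k}$. It preserves the pairing because $r_k^{-1}+r_{-k}^{-1}=q^k+q^{-k}$.
\end{proof}

\subsection{Vertex operators}
Consider the Fock space of the Heisenberg algebra $[\al_k,\al'_l]=k(\al,\al')\delta_{k+l,0}$, with level operator $\N$. Take a copy $\pi_\la$ of it for each $\la$ in the root lattice, and let $\Omega$ be the vacuum of $\pi_0$. On $\pi_\la$ put $L_0=\N+(\nu,\la)+\beta^2(\la,\la)/2$. For a root $\al$, the operator
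$$
V_\al=\exp\Big(\beta\sum_{k>0}\frac{\al_{-k}}k\Big)\exp\Big(-\beta\sum_{k>0}\frac{\al_k}k\Big)
$$
maps $\pi_\la$ to the completion of $\pi_{\la+\al}$, and $V_\al^*=V_{-\al}$. Put $V_\al(u)=e^{iuL_0}V_\al e^{-iuL_0}$. Let $V_{\al,k}$ be the component of $V_\al$ that raises the level by $k$.

\begin{lem}\label{bounds}
{\rm (i)} If $b>2\beta^2$, the operator $\sum_kV_{\al,k}^*(\N+1)^{-b}V_{\al,k}$ is bounded.

{\rm (ii)} $\|e^{-t\N}V_\al e^{-t\N}\|\le c\,(1+t^{-\beta^2})$ for $t>0$.
\end{lem}

\begin{proof}
(i) We use a device from \cite{TL}. Write $(1-y)^{2\beta^2-1}=\sum_jc_jy^j$; the $c_j$ decrease and are comparable to $(j+1)^{-2\beta^2}$. Normal ordering gives, for every $k$,
$$
\sum_{j\ge0}c_j\big(V_{\al,k-j}^*V_{\al,k-j}+V_{\al,k+j+1}V^*_{\al,k+j+1}\big)=1 .
$$
So if $v$ is homogeneous, the part of $V_\al v$ of level at most $L$ has squared norm at most $\|v\|^2/c_L$. Now sum by parts.

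(ii) The operator is $e^{a^*(\varphi)}\Gamma(A)e^{-a(\varphi)}$, where $\Gamma$ is second quantization. On the $k$th one-particle level $A=e^{-2tk}$, and $\varphi$ has squared norm $2\beta^2e^{-2tk}/k$. Choose isometries $J_1,J_2$ into a larger space with $J_1^*J_2=A$, and put $\psi=(J_1+J_2)(1+A)^{-1}\varphi$. Our operator is $\Gamma(J_1)^*e^{a^*(\psi)}e^{-a(\psi)}\Gamma(J_2)$. Its norm is at most $e^{\|\psi\|^2/2}$, and $\|\psi\|^2/2=\sum_k2\beta^2/(k(e^{2tk}+1))$.
\end{proof}

Write the powers of $\N+\Lambda$ as Laplace integrals. Then (ii) shows, for $\Lambda\ge1$ and $\beta^2<b\le1/2$, that $(\N+1)^{-b}V_\al(\N+1)^{-b}$ is bounded and that
\begin{equation}\label{res}
\begin{aligned}
\|(\N+\Lambda)^{-1/2}V_\al(\N+\Lambda)^{-1/2}\|&\le c\Lambda^{\beta^2-1},\\
\|(\N+\Lambda)^{-1/2}V_\al(\N+1)^{-b}\|&\le c\Lambda^{\beta^2-1/2}.
\end{aligned}
\end{equation}

\section{The ground state energy}\label{state}

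\subsection{The Hamiltonian}
Let $\mathcal H$ be the subspace of $\bigoplus_\la\pi_\la\otimes\pi_\la$ on which the two levels agree. We write $\Omega$ also for $\Omega\otimes\Omega$. The Hamiltonian of \eqref{lagr} on a circle of length $2\pi$ is
$$
\mathsf H=\mathsf H_0-\mu O,\qquad \mathsf H_0=L_0\otimes1+1\otimes L_0,\qquad O=\sum_{i=0}^n\int_0^{2\pi}V_{\al_i}(x)\otimes V_{\al_i}(-x)\,dx .
$$
We omit the Casimir constant $-n/12$. Here $\nu=0$; small $\nu$ will be used in the proof. Expanding in $\mu$ gives the partition function of the Coulomb gas on the cylinder $[0,T]\times S^1$:
$$
\Xi_T=\langle\Omega,e^{-T\mathsf H}\Omega\rangle=\sum_{k\ge0}\frac{\mu^{kh}}{\prod_i(ka_i)!}\int\prod_{a<b}\Big|2\sinh\frac{w_a-w_b}2\Big|^{2\beta^2(\al_{i_a},\al_{i_b})}\prod_ad^2w_a .
$$
In the $k$th term, $ka_i$ of the points carry the charge $\al_i$.

\begin{prop}\label{ham}
The forms $\mathsf H(\mu)$ define a holomorphic family of operators with compact resolvent. For $\mu\ge0$ the limit $E(\mu)=-\lim_{T\to\infty}T^{-1}\log\Xi_T$ exists. It is an algebraically simple eigenvalue of $\mathsf H$, and no eigenvalue has smaller real part. It is real analytic in $\mu$, continuous in $(\beta,\mu)$, and tends to $-\infty$ as $\mu\to\infty$, locally uniformly in $\beta$. Moreover $E(\mu)=-\mathcal C\mu^h+O(\mu^{2h})$ with $\mathcal C>0$.
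\end{prop}

Explicitly, $\mathcal C$ is $2\pi/\prod_i a_i!$ times the integral of the $k=1$ integrand over the infinite cylinder, with one point fixed.

\begin{proof}
We have $O=2\pi\sum_{i,k}V_{\al_i,k}\otimes V_{\al_i,k}$. Fix $2\beta^2<b<1$ and put $D=(\N+1)^{b/2}$. Then
$$
\langle\Psi,(V_{\al,k}\otimes V_{\al,k})\Psi'\rangle=\langle(D^{-1}V_{\al,k}^*\otimes D)\Psi,(D\otimes D^{-1}V_{\al,k})\Psi'\rangle .
$$
By Cauchy--Schwarz and Lemma \ref{bounds}(i), $(\mathsf H_0+1)^{-b/2}O(\mathsf H_0+1)^{-b/2}$ is bounded, locally uniformly in $\beta$. So $O$ is form compact, and $\mathsf H$ is a family of type (B) \cite{Ka} that depends continuously on $\beta$. The Dyson series converges and gives the formula for $\Xi_T$.

We now use positivity in the manner of \cite{Li}. A vector of $\mathcal H$ is a block diagonal Hilbert--Schmidt operator $\Psi$ on $\bigoplus_\la\pi_\la$, with one block for each $\la$ and each level. The $V_{\al,k}$ are real, so $O\Psi=2\pi\sum V_{\al_i,k}\Psi V_{\al_i,k}^*$. Hence $e^{-T\mathsf H}$, and $(\mathsf H+c)^{-1}$ for large $c$, preserve the cone $\Psi\ge0$.

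Suppose a non-zero graded subspace is invariant under all $V_{\al_i,k}$. It is then invariant under the normally ordered products of total charge zero. Expanding these near the diagonal, we see that it is invariant under the Heisenberg algebra. The $\al_i$ generate the root lattice as a monoid, so the subspace is everything. Thus for $\mu>0$ the resolvent sends each non-zero $\Psi\ge0$ to an operator whose blocks are all positive definite.

By the Krein--Rutman theorem for irreducible compact operators \cite[Appendix, 3.2]{Sc}, its spectral radius $(E+c)^{-1}$ is an algebraically simple eigenvalue. The left and right eigenvectors are not orthogonal to $\Omega$. Letting $c\to\infty$ shows that $E$ has least real part. Simplicity gives analyticity and continuity.

Positivity also gives $\Xi_{T+T'}\ge\Xi_T\Xi_{T'}$, so $T^{-1}\log\Xi_T$ converges to its supremum. The limit is the abscissa of convergence of the Laplace transform $\langle\Omega,(\mathsf H+c)^{-1}\Omega\rangle$, which is $-E$. In particular $E\le-\log\Xi_1\to-\infty$. The last claim is the lowest order of perturbation theory.
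\end{proof}

\subsection{Statement}
Define increasing functions, vanishing at $-\infty$, by
$$
\phi_{ii}(\theta)=-2\arg(1-q^2e^{\theta/\rho}),\qquad \phi_{ij}(\theta)=2\arg(1+qe^{\theta/\rho})\quad(i\sim j),
$$
and put $\phi_{ij}=0$ otherwise. The matrix $K=(\phi'_{ij}/2\pi)$ is even, and its non-zero entries are comparable to $e^{-|\theta|/\rho}$. Its transform $\widehat K(y)=\int K(\theta)e^{y\theta}d\theta$ is given by
\begin{equation}\label{Khat}
1-\widehat K(y)=\frac{\sin(\pi y\xi/h)}{\sin(\pi y\rho)}\,C(e^{\pi iy/h}),\qquad |y|<1/\rho .
\end{equation}
Thus $\widehat K(\pm1)$ fixes Perron vectors, and $\widehat K(0)=1-\beta^2C$ has spectral radius less than one. Put $G=\sum_{p\ge1}K^{*p}$.

For a Perron vector $\mathsf M$, the {\em Bethe Ansatz equations} for real numbers $\theta_{ik}$ $(i\in I$, $k\ge1)$ are
\begin{equation}\label{BAE}
\begin{gathered}
Z_i(\theta_{ik})=\pi(2k-1),\qquad \lim_{k\to\infty}\big(\theta_{ik}-\log(2k/\mathsf M_i)\big)=0,\\
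\text{where}\quad Z_i(\theta)=\sum_{j,l}\big(\phi_{ij}(\theta-\theta_{jl})-\phi_{ij}(-\theta-\theta_{jl})\big).
\end{gathered}
\end{equation}

\begin{thm}\label{main}
For every $0<\beta^2<1/2$ there is a Perron vector $\mathbf m$ such that the following holds for all $\mu>0$, with $\mathsf M=\mu^{1/(2-2\beta^2)}\mathbf m$.

{\rm (i)} The system \eqref{BAE} has a unique solution, and
\begin{equation}\label{energy}
E(\mu)=-\frac1\pi\sum_{i,j,k,l}\phi_{ij}(-\theta_{ik}-\theta_{jl}).
\end{equation}

{\rm (ii)} Put $\mathsf L_i=\log(1+e^{iZ_i})$. For small $\eta>0$ and real $\theta$,
\begin{align}
Z(\theta)&=2\pi\mathsf M\sinh\theta-2\Im\int_{\R+i\eta}G(\theta-\theta')\,\mathsf L(\theta')\,d\theta',\label{nlie}\\
E(\mu)-\frac n{12}&=-2\pi\mathsf f-\frac1\pi\Im\int_{\R+i\eta}\langle\mathsf M,\mathsf L(\theta)\rangle\sinh\theta\,d\theta,\label{ddv}
\end{align}
where
$$
\mathsf f=\frac{\langle\mathsf M,\mathsf M\rangle}{2h}\,\frac{\sin(\pi/h)\sin(\pi\xi/h)}{\sin(\pi(1+\xi)/h)} .
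$$
The integral in \eqref{ddv} is exponentially small in $|\mathsf M|$ as $\mu\to\infty$.

{\rm (iii)} For $\g=\mathfrak{sl}_h$,
$$
\mathsf M_i=\frac{2\sin(\pi i/h)}{\sin(\pi/h)}\,\frac{\Gamma(\xi/h)}{\Gamma((1+\xi)/h)\,\Gamma(1-1/h)}\left(\frac{\pi\mu\,\Gamma(1-\beta^2)}{\Gamma(\beta^2)}\right)^{1/(2-2\beta^2)} .
$$
\end{thm}

Changing the circumference to $\ell$ multiplies $\mu$ by $(\ell/2\pi)^{2-2\beta^2}$ and energies by $2\pi/\ell$. This gives:

\begin{cor}
The pressure of the Coulomb gas with charges $\al_0,\dots,\al_n$ on a cylinder of circumference $\ell$ equals $\mathsf f-\pi n/6\ell^2+O(e^{-c\ell})$ as $\ell\to\infty$.
\end{cor}

\begin{rem}
In all types $\mathbf m$ is determined by the single integral $\mathcal C$, by comparing the leading terms of \eqref{energy} as $\mu\to0$. So the lowest Coulomb integral determines all the higher ones, and also the pressure. The $\mathsf M_i$ are expected to be the soliton masses; we neither prove nor use this.
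\end{rem}

\section{Bethe Ansatz}\label{bethe}

\subsection{The chiral equations}
Fix a Perron vector $\mathsf m$ and a regular dominant $\nu_0$; both are chosen in Section \ref{opers}. Let $s\ge0$ and $\nu=s\nu_0$. Let $J_{i1}<J_{i2}<\cdots$ be elements of $\mathbb Z+\frac12$ with $J_{ik}=k-\frac12$ for large $k$. The {\em chiral equations} are
\begin{equation}\label{chiral}
\begin{gathered}
Z_i(\theta_{ik})=2\pi J_{ik},\qquad \lim_{k\to\infty}\big(\theta_{ik}-\log(k/\mathsf m_i)\big)=0,\\
\text{where}\quad Z_i(\theta)=-2\pi(\nu,\al_i)+\sum_{j,l}\phi_{ij}(\theta-\theta_{jl}).
\end{gathered}
\end{equation}
We deform them by {\em sources} $\tau_1,\tau_2,\ldots\in\C^I$. Put
\begin{equation}\label{QB}
Q_i(x)=\exp\Big(-\sum_{k>0}\tau_{i,k}\frac{x^{-k}}k\Big)\prod_l\big(1-o(i)\,x\,e^{-\theta_{il}/\rho}\big),
\end{equation}
and add $-2\sum_k\sin(\pi k\beta^2)(C(q^k)\tau_k)_i\,x^{-k}/k$ to $Z_i(\theta)$, where $x=o(i)e^{\theta/\rho}$. Then $e^{iZ_i}$ is the ratio of the two terms on the left of \eqref{TQ}.

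Let $\{Z\}\in[-\pi,\pi)$ denote $Z$ modulo $2\pi$.

\begin{lem}\label{ift}
{\rm (i)} Each of \eqref{BAE} and \eqref{chiral} has at most one solution.

{\rm (ii)} For \eqref{BAE} we have $Z=2\pi\mathsf M\sinh\theta-G*\{Z\}$. For \eqref{chiral} the function $Z-2\pi\mathsf me^\theta$ is bounded, locally uniformly in $s\ge0$.

{\rm (iii)} A solution of \eqref{chiral} extends to a holomorphic family in $(s,\tau)$, in which $\theta_{ik}$ changes by $O(1/k)$. Here $\sum|\tau_k|r^{-k}$ is small, for a fixed $r<\min e^{\theta_{ik}/\rho}$. A solution of \eqref{BAE} extends likewise in the scale of $\mathsf M$, with $\theta_{ik}+\log\mathsf M_i$ changing by $O(1/k)$.
\end{lem}

\begin{proof}
(i) The difference of two solutions tends to zero. Consider the equation with the index $(i,k)$ at which its modulus is largest. All terms change in the same direction, some strictly, which is impossible.

(ii) Let $n_i(\theta)$ count the roots below $\theta$; for \eqref{BAE}, extend it to an odd function. Then $Z=-2\pi((\nu,\al_i))_i+2\pi K*n$. The function $Z-2\pi n$ is bounded, and for \eqref{BAE} it equals $\{Z\}$. So $Z-K*Z$ is bounded, and $1+G*$ provides a bounded solution of the same equation. Subtract this solution and the stated leading term from $Z$. The remainder satisfies $f=K*f$ and $f=o(\cosh\theta)$. Since $K*$ is positive and fixes $\mathsf m\cosh\theta$, we get $f=0$.

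(iii) The equations define a holomorphic map from the space of sequences $\eta_{ik}=O(1/k)$ to $\ell^\infty$, because $\sum_lK_{ij}(\theta_{ik}-\theta_{jl})(1/k+1/l)$ is bounded. Its derivative is $Z_i'(\theta_{ik})(\eta-P\eta)_{ik}$, where $Z_i'(\theta_{ik})\sim2\pi k$. Up to a compact operator,
$$
(P\eta)_{ik}=\frac{2\pi}{Z_i'(\theta_{ik})}\sum_{j,l}K_{ij}(\theta_{ik}-\theta_{jl})\,\eta_{jl}.
$$
This positive operator maps $(\mathsf m_j/l)$ to a sequence asymptotic to $(\widehat K(0)\mathsf m)_i/k$. So its essential spectral radius is less than one, and the derivative is Fredholm of index zero. The derivative is injective by the argument of (i). Now apply the implicit function theorem.
\end{proof}

We write $F^B_k(s;\tau)$ for the positive modes of \eqref{QB} along this family. Let $E^B(\mathsf M)$ be the right side of \eqref{energy}.

\begin{prop}\label{massive}
Suppose \eqref{chiral} has a solution for $s=0$ and $J_{ik}=k-\frac12$. Then \eqref{BAE} has a solution for every $\mathsf M=2\mathsf z^{\rho/2}\mathsf m$ with $\mathsf z>0$. The function $E^B$ is real analytic in $\mathsf z\ge0$, and for small $\mathsf z$
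\begin{equation}\label{glueB}
E^B=-\frac2\pi\sum_{k>0}\frac{\sin\pi k\beta^2}k\,\mathsf z^k\langle H_k,C(q^k)H_k\rangle,\qquad H_k=F_k^B(0;\mathsf zH_1,\mathsf z^2H_2,\dots).
\end{equation}
\end{prop}

\begin{proof}
Shift all roots by $\frac\rho2\log\mathsf z$. Then \eqref{BAE} becomes the chiral system with sources $\tau_k=\mathsf z^kH_k$. The implicit function theorem applies at $\mathsf z=0$, and expanding $\phi_{ij}$ gives \eqref{glueB}. The set of $\mathsf z$ with a solution is open by Lemma \ref{ift}(iii). It is closed because (ii) bounds $\mathsf M_i\sinh\theta_{ik}-k$ uniformly. By uniqueness the local families agree.
\end{proof}

\subsection{The integral equation}

\begin{prop}\label{inteq}
Any solution of \eqref{BAE} satisfies \eqref{nlie}, and $E^B$ satisfies \eqref{ddv}. The integral in \eqref{ddv} is exponentially small for large $\mathsf M$.
\end{prop}

\begin{proof}
By \eqref{Khat}, $G$ is holomorphic in a strip. Its transform has its first pole at $y=1$, so as $\theta\to+\infty$
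$$
G(\theta)=g_1\frac{\mathsf M\mathsf M^t}{\langle\mathsf M,\mathsf M\rangle}e^{-\theta}+O(e^{-(1+\delta)\theta}),\qquad g_1=\frac{\langle\mathsf M,\mathsf M\rangle}{4\pi\mathsf f},
$$
and this may be differentiated. For small $\eta$ we have $\Re K(\theta+i\eta)\ge K(\theta)/2$. Hence $\Im Z_i(\theta+i\eta)\ge c\eta Z_i'(\theta)$. Also $Z_i'>0$ and $Z'=2\pi\mathsf M\cosh\theta+O(1)$, uniformly in $\mathsf M$. So $\mathsf L$ decays doubly exponentially on $\R+i\eta$, and is exponentially small for large $\mathsf M$. Since $\{Z\}=2\Im\mathsf L$ on $\R$, Lemma \ref{ift}(ii) gives \eqref{nlie}.

Put $\mathcal J=2\Im\int_{\R+i\eta}\langle\mathsf M,\mathsf L\rangle\sinh\theta\,d\theta$. As $Z$ is odd, \eqref{nlie} gives
\begin{equation}\label{Zas}
Z(\theta)=\pi\mathsf M(e^\theta-Be^{-\theta})+o(e^{-\theta}),\qquad B=1+\frac{g_1\mathcal J}{\pi\langle\mathsf M,\mathsf M\rangle},
\end{equation}
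as $\theta\to+\infty$, together with its derivatives.

Add the equations \eqref{BAE} with $k\le N_i$, and use $\phi_{ij}(\theta)+\phi_{ij}(-\theta)=2\pi\widehat K_{ij}(0)$. We obtain
$$
-\pi E^B=\lim\Big(\sum_{i,j}\ \sum_{k\le N_i,\ l>N_j}\phi_{ij}(\theta_{ik}-\theta_{jl})-\pi\beta^2\langle N,CN\rangle\Big).
$$
Take $N_i=Z_i(\theta_*)/2\pi+O(1)$ with $\theta_*\to\infty$. Apply the midpoint Euler--Maclaurin formula in the variables $Z_i/2\pi$ and $Z_j/2\pi$. The sum becomes the integral $\mathcal I(N)$ over $Z_i<2\pi N_i$, $Z_j>2\pi N_j$, plus the boundary term
$$
-\frac{2\pi}{24}\sum_i\frac{(K*Z')_i}{Z_i'}(\theta_*)\longrightarrow-\frac{\pi n}{12}.
$$
The remainder, and the part of the integral with $Z_i<0$, are $O(|N|^{1-1/\rho}+|N|^{-1}\log|N|)$.

The $N_i$-derivative of $\mathcal I(N)-\pi\beta^2\langle N,CN\rangle$ is the value of $(K*Z-Z)_i$ at the cut, which tends to zero. So we may take $N=Z(\theta_*)/2\pi$ exactly. Then
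$$
\mathcal I(N)=\frac1{4\pi^2}\int_0^\infty\!\!\int_{\theta_*-y}^{\theta_*}\langle Z'(\theta),\phi(-y)Z'(\theta+y)\rangle\,d\theta\,dy .
$$
Insert \eqref{Zas}; its error term contributes $o(1)$ by dominated convergence. Put $\hat k(y)=\langle\mathsf M,\widehat K(y)\mathsf M\rangle/\langle\mathsf M,\mathsf M\rangle$, so that $\hat k(1)=1$ and $\hat k'(1)=1/g_1$. Integration by parts gives
$$
\mathcal I(N)=\frac{\pi\langle\mathsf M,\mathsf M\rangle}4\Big((1-\hat k(0))(e^{2\theta_*}-2B)+\frac{2B}{g_1}\Big)+o(1).
$$
The first term cancels $\pi\beta^2\langle N,CN\rangle$. Hence $E^B-n/12=-\langle\mathsf M,\mathsf M\rangle B/2g_1=-2\pi\mathsf f-\mathcal J/2\pi$.
\end{proof}

\section{Quantum KdV system with an impurity}\label{kdv}

In this section $\beta$ and $\nu$ are generic, unless stated otherwise.

\subsection{Evolution in real time}
A product of vertex operators $V_{\al^{a}}(u_a)$ of total charge zero has vacuum expectation
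$$
e^{i\sum_au_a(\nu,\al^a)}\prod_{a<b}\Big(2i\sin\frac{u_a-u_b-i0}2\Big)^{\beta^2(\al^a,\al^b)} .
$$
Inserting $e^{-\delta\N}$ between the factors moves the $u_a$ into the complex domain. Let $r_a$ be half the distance from $u_a$ to the nearest other point, capped at $1$. Spread each charge over a circle of radius $r_a$ and use positivity of the electrostatic energy. This gives Onsager's bound $c\prod_ar_a^{-\beta^2}$. The bound increases if we forget the imaginary parts, and it is then locally integrable, since $2\beta^2<1$.

So products of vertex operators, integrated against bounded functions of compact support, converge as $\delta\to0$. They act, along with their adjoints and $e^{itL_0}$, on the space $\mathcal D$ that they generate from $\Omega$. The same holds on two copies of the Fock spaces, with joint test functions. We have
\begin{equation}\label{exch}
V_\al(u)V_{\al'}(u')=q^{(\al,\al')}V_{\al'}(u')V_\al(u)\qquad(0<u-u'<2\pi).
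\end{equation}
For an interval $A$ put $X_i^A=\int_AV_{\al_i}(u)\,du$, and write $X_i=X_i^{[0,2\pi]}$.

Let $W$ be a weight module over $U^-$, the {\em impurity}. On the weight zero part of $\mathcal D\otimes W$ consider
$$
\mathsf H_W=L_0-2g\sin(\pi\beta^2)\sum_iV_{\al_i}\otimes f_i .
$$
Its formal evolution group is $U(t)=\Theta(t)e^{itL_0}$, where for $t\ge0$
$$
\Theta(t)=\sum_p\big((q^{-1}-q)g\big)^p\sum_{i_1,\dots,i_p}\int_{0<u_1<\dots<u_p<t}V_{\al_{i_1}}(u_1)\cdots V_{\al_{i_p}}(u_p)\otimes f_{i_1}\cdots f_{i_p}.
$$

\begin{lem}\label{comm}
The assignment $e_i\mapsto gX_i$ makes $M=\mathcal D$ a $U^+$-module. With the notation \eqref{TK}, we have $U(2\pi)=\mathsf K$ and $[T_V,U(t)]=0$.
\end{lem}

\begin{proof}
Let $A=[0,t]$ with $t\le2\pi$. Use \eqref{exch} to sort a product of the $X_i^A$ into ordered integrals. The coefficients are those of the multilinear part of the iterated coproduct of the same product of the $e_i$. So the Serre relations hold, and $(\Delta\otimes1)R=R_{13}R_{23}$ shows that $\bar R$ evaluates to $\Theta(t)$; compare \cite{BHK}. Since $e^{2\pi iL_0}=q^{(\la,\la)}\zeta^{-\la}$ on $\pi_\la$, we get $U(2\pi)=\mathsf K$.

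Let $B=[t,2\pi]$. Adjoin a grading $\la_A$ that counts the charge inserted in $A$, and put $\la_B=\la-\la_A$. By \eqref{exch}, $gX_i^A$ and $q^{-(\al_i,\la_A)}gX_i^B$ define commuting actions, whose tensor product is $M$. Let $T_{AB}=T_V$, and let $T_{BA}$ be the transfer matrix for the opposite order. The Yang--Baxter equation and cyclicity of the trace give
$$
T_{AB}\,R_{AW}\zeta_A^{-1}=R_{AW}\zeta_A^{-1}\,T_{BA}.
$$
In total weight zero, $R_{AW}\zeta_A^{-1}=\Theta(t)\,q^{(\la_A,\la)}\zeta^{-\la_A}$. The generators in $T_{BA}$ are $q^{-(\al_i,\la_A)}gX_i^B+q^{(\al_i,\la_B)}gX_i^A$. Conjugation by $q^{(\la_A,\la)}\zeta^{-\la_A}$ turns them into $gX_i^B+gX_i^{A+2\pi}=ge^{itL_0}X_ie^{-itL_0}$. Hence $T_V\Theta(t)=\Theta(t)e^{itL_0}T_Ve^{-itL_0}$.
\end{proof}

\begin{lem}\label{proj}
There is an idempotent $\Pi\equiv|\Omega\rangle\langle\Omega|\otimes1\bmod g$ that commutes with all $T_V$ and $U(t)$. On its image $U(t)=e^{it\E}$ with $\E=O(g)$. If $W$ is finite-dimensional and its zero weight space is a line, then $\E$ is the Rayleigh--Schr\"odinger series for the eigenvalue of $\mathsf H_W$ issuing from $0$.
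\end{lem}

\begin{proof}
Modulo $g$, $\mathsf K$ acts by $q^{(\la,\la)}\zeta^{-\la}$, which equals $1$ only for $\la=0$. Modulo $g^p$, the $\mathsf K$-orbit of a vector meets finitely many $\la$, so $\mathsf K$ is locally finite. Let $P$ project onto its generalized eigenspace with eigenvalue $1$, and put $\E=(2\pi i)^{-1}\log\mathsf K$ there. Then $U(t)e^{-it\E}P$ is $2\pi$-periodic. Let $\Pi$ be its average.

Modulo $g^p$ and on vectors with $\la=0$, we have $\Pi=\int\psi(t)U(t)\,dt$ for a fixed bounded $\psi$ of compact support. So in the last case $e^{2\pi i\E}=\langle\mathsf K\Pi\rangle/\langle\Pi\rangle$ is a fixed expression in the vacuum expectations of $U(t)$. Replace $V_\al$ by $e^{-\delta\N}V_\al e^{-\delta\N}$. The perturbation is now bounded, and the same expression gives its Rayleigh--Schr\"odinger series. As $\delta\to0$, the expression converges by dominated convergence. The series converges termwise because the perturbations converge in the form norm, by Lemma \ref{bounds}(ii).
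\end{proof}

\subsection{Universality}
Give $\tau_k$ the weight $k$. Put $\zeta^+=\zeta$ and $\zeta^-=w_0\zeta$.

\begin{prop}\label{univ}
There are power series $F_k^\pm(\nu;\tau_1,\tau_2,\dots)$, independent of $W$, with the following properties. On the image of $\Pi$ we have $T_V=\chi_V[Q^\pm;\zeta^\pm]$, where $Q^-=\mathbf R_\nu Q^+$, and the modes satisfy
\begin{gather}
H_k^\pm=\ep^kF_k^\pm(\nu;\ep H^\pm_{-1},\ep^2H^\pm_{-2},\dots)\qquad(k>0),\label{graph}\\
\E=-\frac1\pi\sum_{k>0}\frac{\sin\pi k\beta^2}k\,\langle H^\pm_k,C(q^k)H^\pm_{-k}\rangle .\label{bil}
\end{gather}
The map $\mathbf R_\nu$ takes formal solutions of \eqref{graph} with the sign $+$ to solutions with the sign $-$. For each sign, the form $\sum_kk^{-2}\sin(\pi k\beta^2)\langle F^\pm_k,C(q^k)\,d\tau_k\rangle$ is closed.
\end{prop}

\begin{proof}
We treat the sign $+$. For the sign $-$, replace highest vectors by lowest ones.

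{\em Step 1: reduction to $U^-$.} It suffices to take $W=U^-$. Its zero weight space is $U^-_0=\bigoplus_pU^-_{p\delta}$, graded by multiples of the imaginary root. The image of $\Pi$ is a free right $U_0^-[[\ep]]$-module of rank one. So $\E$ and the coefficients of the $T_V$ become commuting elements of $U_0^-[[\ep]]$.

The equations $T_{V_i(x)}=\chi_q(V_i(x))$ can be solved uniquely, order by order, for series $Y_{i,x}$ with leading term $\zeta^{\omega_i}$. Indeed, the determinant of the linearized system in each mode is a Laurent polynomial in $\zeta$, and its dominant term is non-zero. Write $Y_{i,x}=\zeta^{\omega_i}e^{y_i}Q_i(x/q)/Q_i(xq)$. By homogeneity, the coefficient of $\ep^p$ in $H_k$ lies in $U^-_{(p-k)\delta}$.

We claim that the centralizer in $U_0^-$ of the $H_{i,-1}|_{\ep=0}$ is $\C[H_{i,-k}|_{\ep=0}]_{i\in I,\,k>0}$. The method is that of \cite{Ry}. The $H_{i,-1}|_{\ep=0}$ span the same space as the coefficients of $x^{-1}$ in the $T_{V_i(x)}|_{\ep=0}$. When $\zeta\to\infty$ in a suitable chamber, this space tends to the span of the Drinfeld generators $h_{i,-1}$, by the factorization of $R$ \cite{FR}. At $q=1$ these become $\h\otimes t^{-1}$, inside the enveloping algebra of a maximal nilpotent subalgebra of $\ghat$.

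As a module over $\h\otimes t^{-1}$, that enveloping algebra is a symmetric algebra. A product of symmetric powers of the loop root spaces in it is a space of polynomials in variables $y_{\al,l}$. On it $X\otimes t^{-1}$ acts as multiplication by $\sum\al(X)y_{\al,l}$, which is injective for generic $X$. So the centralizer at $q=1$ is $S(t^{-1}\h[t^{-1}])$. By semicontinuity, its graded dimension bounds that of our centralizer. On the other hand, the $H_{i,-k}|_{\ep=0}$ are algebraically independent by \eqref{top}. The claim follows.

By induction on the order in $\ep$, every element commuting with the $H_{i,-1}$ is a power series in $\ep$ whose coefficients are polynomials in the negative modes. This applies to $H_k$, $y_i$ and $\E$, and gives \eqref{graph}.

{\em Step 2: highest vectors.} Take $W$ as in (F3), so that $\Pi$ has rank one. We claim that $y_i=0$ and that the negative modes are exactly those of \eqref{top}. This follows from the same identity on the image of the projector $P$ from Lemma \ref{proj}, which is an identity in $U^+\otimes\operatorname{End}W$.

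Tensor products of fundamental modules separate the points of $U^+$. Indeed, their matrix elements detect the multilinear part of the iterated coproduct, which is injective \cite{Lus}. So we may take $M$ to be such a product. Then (F3) applies, and on the image of $P$ the series $Q^M\mathcal Q$ equals $1$ modulo $\ep$. It therefore contributes only positive modes, as claimed.

The values \eqref{top} are Zariski dense in any finite set of negative modes. So $y_i=0$ for all $W$. Lemma \ref{refl} and uniqueness of the $Y_{i,x}$ give $Q^-=\mathbf R_\nu Q^+$. For $W=U^-$ the negative modes are algebraically independent, which gives the statement about formal solutions.

{\em Step 3: the energy.} Keep this $W$, and let the $z_a$ be generic. Normalize the finite-dimensional $R$-matrices to fix the product of highest vectors. Then $R_{ab}R_{ba}=1$, and $R_{V_i(z),V_i(z)}$ is the permutation. So the normalized $T_{V_{i_a}(x)}$ at $x=z_a$ equals
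$$
\mathsf K_a=R_{a,a+1}^{-1}\cdots R_{a,N}^{-1}\,R_{M,a}\,\zeta'_a\,R_{a,1}^{-1}\cdots R_{a,a-1}^{-1},
$$
where $\zeta'$ is the shifted twist. The product $\mathsf K_N\cdots\mathsf K_1$ telescopes to a constant multiple of $\mathsf K$.

At $x=z_a$ only the highest monomial of the $q$-character survives, because the permutation has rank one between highest vectors of $V_{i_a}(z_a)$. So the eigenvalue $\kappa_a$ of $\mathsf K_a$ satisfies
$$
\log\kappa_a=\mathrm{const}+\sum_{k>0}(1-q^{-2k})H_{i_a,k}\,z_a^k/k .
$$
Summing over $a$ and using \eqref{top} gives \eqref{bil} for this $W$, hence for all $W$.

Now $\mathsf K_1$ depends on $z_2$ only through its first factor $R_{12}^{-1}$, and $\mathsf K_2$ depends on $z_1$ only through its last factor $R_{12}$. Write $\langle\,\cdot\,\rangle=\Tr(\Pi\,\cdot\,)$. First order perturbation theory gives
$$
z_2\partial_{z_2}\log\kappa_1=-\langle R_{12}^{-1}z_2\partial_{z_2}R_{12}\rangle=\langle R_{12}^{-1}z_1\partial_{z_1}R_{12}\rangle=z_1\partial_{z_1}\log\kappa_2 .
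$$
The eigenvalues do not depend on the order of the factors of $W$. So $\sum_a\log\kappa_a\,d\log z_a$ is closed. By \eqref{top} this is the last claim.
\end{proof}

\subsection{Dependence on the momentum}
Put $\sigma=(1+|s|)^{h-1-h\beta^2}$.

\begin{prop}\label{est}
Consider the coefficient in $F_k^\pm$ of a monomial of weight $p-k$. It extends holomorphically to a neighborhood of the set of $\nu$ with $\pm\Re\nu$ dominant. For $\nu=\pm s\nu_0$ with $\Re s\ge0$ it is $O(\sigma^{-p})$. If $p\ge2$, it is $o(\sigma^{-p})$ as $s\to+\infty$.
\end{prop}

\begin{proof}
By closedness and \eqref{bil}, $F^+$ is obtained from the gradient of $\E(\tau)$ by dividing the part of weight $p$ by $p$ and applying a constant matrix in each mode. So the coefficient is a linear combination, independent of $\nu$, of the coefficients of $\ep^p$ in $\E$ for finitely many $W$ as in (F3).

Let $\mathsf B=\sum_iV_{\al_i}\otimes f_i$, and let $\mathsf R$ be the reduced resolvent of $L_0$. By Lemma \ref{proj}, the coefficient of $\ep^p$ is a combination of products of numbers $\langle\mathsf B\mathsf R^{p_1}\mathsf B\cdots\mathsf R^{p_j}\mathsf B\rangle$. Each product contains $ph$ factors $\mathsf B$. If it has several brackets, then some exponent exceeds $1$. All intermediate charges $\la$ are sums of positive roots, which proves holomorphy.

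Put $\Lambda=1+|s|$. For $\la\neq0$ we have $|L_0|\ge c(\N+\Lambda)$. Cut each bracket into excursions between consecutive visits to $\la=0$. An excursion has length $jh$ with $j\ge1$, and by \eqref{res} it contributes $O(\Lambda^{jh(\beta^2-1)+1})$. This gives the bound $O(\sigma^{-p})$. We gain a factor $\Lambda^{-1}$ if some $j\ge2$, or if an exponent at $\la\ne0$ exceeds $1$.

In the remaining cases with $p\ge2$, some bracket starts with an excursion of length $h$ that ends orthogonally to $\Omega$. Multiply the resulting vector by $\sigma(\N+1)^{-1/2}$. By \eqref{res} with $b<1/2$, it stays in a compact set. Write the resolvents as integrals over imaginary time. Each component of the vector is then an integral of the positive integrand of the vacuum component, times a factor bounded by a multiple of the total time. That factor gains $s^{-1}$. So the vector tends to zero weakly, hence in norm. The sign $-$ is the same.
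\end{proof}

In particular $F^+(0;\tau)=F^-(0;\tau)$, by Lemma \ref{refl}. We denote this series by $F(\tau)$.

\subsection{Light-cone quantization}
We now take for $W$ a second copy of $\mathcal D$, with weights negated and $f_i=gX_i$. Put
$$
g^2=\frac\mu{4\sin\pi\beta^2}.
$$

\begin{prop}\label{glue}
For generic $\beta$, the Taylor series of $E(\mu)$ is twice the right side of \eqref{bil}, where the modes form the unique formal solution of
$$
H_k=\ep^kF_k(\ep H_{-1},\ep^2H_{-2},\dots),\qquad H^\vee_k=\ep^kF_k(\ep H^\vee_{-1},\ep^2H^\vee_{-2},\dots).
$$
Here $H^\vee_{i,k}=c_\flat^{-k}H_{i^*,-k}$ for $k\ne0$. In particular $F_1(0)\ne0$.
\end{prop}

\begin{proof}
Let $\nu$ be small and generic. On the Minkowski cylinder use the coordinates $u=t+x$ and $v=t-x$. By \eqref{exch}, the field $\sum_iV_{\al_i}(u)\otimes V_{\al_i}(v)$ commutes with itself at space-like separation. Call the graph of a periodic $1$-Lipschitz function $t(x)$ a {\em slice}. Let $S(\Sigma,\Sigma')$ be the exponential of $-i\mu$ times the integral of the field between two slices, with later times to the right. Locality gives $S(\Sigma,\Sigma'')=S(\Sigma,\Sigma')S(\Sigma',\Sigma'')$. Hence
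$$
U_\Sigma(a,b)=S(\Sigma,\Sigma+(a,b))\,e^{iaL_0}\otimes e^{ibL_0}
$$
is a formal representation of the translations of $(u,v)$, and different slices give conjugate representations. For the slice $t=0$, both $U_\Sigma(a,0)$ and $U_\Sigma(0,a)$ act on $\mathcal H$ as $e^{ia\mathsf H/2}$.

Now take the slice $t=|x|$, $|x|\le\pi$. The translation $(a,0)$ sweeps out the rectangle $[0,a]\times[0,2\pi]$, in which ordering by $t$ is equivalent to ordering by $u$. Since $dt\,dx=du\,dv/2$, the operator $U_\Sigma(a,0)$ is the $U(a)$ of our impurity $W$.

Let $\Pi$ be its projector, and let $\bar\Pi$ be the projector for $U_\Sigma(0,b)$. They commute, and $\Pi\bar\Pi$ has rank one. We have $U_\Sigma(2\pi,0)=U_\Sigma(0,2\pi)$, so both generators act on this line by the same $\E$. Apply the last part of the proof of Lemma \ref{proj} to the slice $t=0$, using the form bound from Proposition \ref{ham}. It shows that $2\E$ is the Rayleigh--Schr\"odinger series of $\mathsf H$.

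We have $(\omega\otimes\omega)R=R_{21}$. So exchanging the two chiral factors turns the monodromy matrix in \eqref{TK} into the inverse of the one for $V^\omega$, and $T_V$ into $T_{V^\flat}$. Therefore the $T_V$ commute with $\bar\Pi$ too. They act on our line by scalars, and $T_V=T_{V^\flat}$ there. By (F2) this means $Q_i^-(x)=Q^+_{i^*}(c_\flat/x)$. Now use \eqref{graph} for both signs and let $\nu\to0$. The last claim holds because $\mathcal C\neq0$.
\end{proof}

\section{Affine opers}\label{opers}

It remains to compute $F$. In this section $\beta$ is generic.

\subsection{Perturbed opers}
Let $\bar p_{-1}\in\g$ be a principal nilpotent element. Let $p_1,\dots,p_n$ span the Kostant slice, with degrees $d_1=1<d_2\le\dots\le d_n=h-1$. Define invariants $I_j(\nu)$ of degree $d_j+1$ by requiring that $\bar p_{-1}+\sum_j I_j(\nu)p_j$ be conjugate to $\bar p_{-1}+\nu$. Put $\gamma_k=\lceil k\beta^2\rceil-k\beta^2\in(0,1)$. We consider the equation $\Psi'=-\mathcal A\Psi$, where
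\begin{equation}\label{oper}
\mathcal A(u)=\bar p_{-1}+\sum_jI_j(\nu)p_j+\big(e^u-\kappa\ep x\,e^{\beta^2u}\big)p_n+\sum_{k>0,\,j}c_{kj}\,x^{-k}e^{\gamma_ku}p_j .
\end{equation}
The $c_{kj}$ are formal variables, and $\kappa$ is a constant chosen below. For $c=0$ this is the ground state oper of \cite{FF2,MRV,FH2} in an exponential coordinate. It is invariant under $(u,x)\mapsto(u-2\pi i,q^2x)$.

We take $\nu_0$ to be the unit vector whose coordinates $(\nu_0,\al_i)$ form a Perron vector. Then $w_0\nu_0=-\nu_0$, and $\nu_0$ lies in the Coxeter plane. In polar coordinates $(s,\varphi)$ on this plane, the dominant chamber is $0<\varphi<\pi/h$ and $\nu_0$ has $\varphi=\pi/2h$. The weight $\omega_i$ projects to the ray $\varphi=0$ if $o(i)=1$, and to $\varphi=\pi/h$ otherwise. The lengths of these projections form a Perron vector.

On the plane, the $I_j$ are dihedral invariants. So $I_j$ depends only on $s$ for $j<n$, and $I_n=as^h\cos h\varphi+bs^h$. Here $a\neq0$, since a Coxeter eigenvector is not nilpotent. Choose the sign of $p_n$ so that $a>0$.

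\begin{lem}\label{dom}
Let $s\ge0$ and $o(i)P\notin(-\infty,0]$, or let $s>0$ and $P=0$. In the representation $V(\omega_i)$ of $\g$, the element $\bar p_{-1}+\sum_j I_j(s\nu_0)p_j+Pp_n$ has a simple eigenvalue $\la_i(P)$ with strictly largest real part. We have $\la_i(0)=s(\omega_i,\nu_0)$. For large $P$,
$$
\la_i(P)=m_i\,(o(i)P)^{1/h}+O(s^2|P|^{-1/h}),
$$
where $m$ is a Perron vector.
\end{lem}

\begin{proof}
Let $o(i)=1$ and $s>0$. The element is conjugate to the point $(s,\varphi)$ of the complexified plane with $as^h\cos h\varphi=P$. We can choose $|\Re\varphi|<\pi/h$. The real part of this point has polar angle $\Re\varphi$, and on such a vector $\omega_i$ is the only weight of $V(\omega_i)$ with maximal value. That value is the real part of $\la_i$, which is $s\cos\varphi$ times the length of the projection of $\omega_i$. The case $s=0$ is the limit $\Im\varphi\to\pm\infty$, and $o(i)=-1$ is symmetric.
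\end{proof}

We recall the construction of \cite{MRV}, with the perturbation included. As $\Re u\to+\infty$, a formal Drinfeld--Sokolov gauge transformation makes \eqref{oper} abelian, order by order in $c$. No constant term remains, since $\beta^2$ is irrational and no exponent of $\ghat$ is divisible by $h$. Integrating term by term gives a formal solution compatible with the symmetry.

For each integer $l$ with $(-1)^l=o(i)$, Levinson's theorem gives a unique solution $\Psi_{i,l}$ in $V(\omega_i)$ that is subdominant on the line $\Im u=\pi l$ and has the formal asymptotics in the strip $|\Im u-\pi l|\le\pi$. The formal variables only add factors of polynomial growth in $e^u$, which do not affect this. Uniqueness of subdominant solutions gives the $\Psi$-system: for $(-1)^l=-o(i)$, the natural map sends $\Psi_{i,l+1}\wedge\Psi_{i,l-1}$ to a non-zero constant times $\bigotimes_{j\sim i}\Psi_{j,l}$.

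As $u\to-\infty$, the dual equation has a Frobenius solution $\psi_i^*=e^{(\omega_i,\nu)u}(v^*+\cdots)$. Here $v^*$ is the transform of the dual highest vector by the unipotent element conjugating the slice to $\bar p_{-1}+\nu$, so it is polynomial in $\nu$. The denominators in the recursion are $\gamma+(\omega_i-\la,\nu)$, where $\gamma>0$ and $\la$ is a weight. Put
$$
\psi_i^*\Psi_{i,l}=\mathrm{const}\cdot e^{\pi il(\omega_i,\nu)}Q_i(q^lx).
$$
By the symmetry, $Q_i$ does not depend on $l$. We define its modes by discarding the constant term of $\log Q_i$.

The equation \eqref{oper} is Weyl invariant. Pairing the $\Psi$-system with $\psi_i^*(\nu)\wedge\psi_i^*(s_i\nu)$ gives \eqref{QQ} with $\wt Q_i=Q_i(s_i\nu)$. Hence \eqref{TQ} holds, and
\begin{equation}\label{operrefl}
Q(w_0\nu)=\mathbf R_\nu Q(\nu).
\end{equation}

\begin{lem}\label{order}
Let $\nu=s\nu_0$. Each Taylor coefficient of the modes in $(\ep,c)$ is a meromorphic function of $s$ of order at most $1$, holomorphic near $\Re s\ge0$. Each Taylor coefficient of $Q_i$ in the variables $c_{kj}x^{-k}$ is entire in $x$, of order at most $\rho$.
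\end{lem}

\begin{proof}
Put $\Lambda=1+|s|+|x|^\rho$. After rescaling by the principal grading, the construction at $+\infty$ is uniform for $e^u\ge c_1\Lambda^h$. The Frobenius series converges uniformly for $u\le-c_2\log\Lambda-c_2$, if $s$ stays away from the zeros of the denominators. In between, Gronwall's inequality loses a factor $e^{O(\Lambda\log\Lambda)}$. This proves the statements on the order.

For holomorphy we need $Q_i\neq0$ at $\ep=c=0$ when $\Re\nu$ is dominant. The argument is that of \cite{FKSZ} for $q$-opers. The $\psi_i^*$ define a flag, which is invariant under the monodromy. The solutions $\Psi_{j,l}$ and $\Psi_{j,l+1}$ define the flag $\mathcal B_l$ of growth on the line $\Im u=\pi(l+\frac12)$. The monodromy takes $\mathcal B_l$ to $\mathcal B_{l+2}$. So the relative positions $w_{(l)}$ of the first flag and $\mathcal B_l$ have period two.

The relative position of $\mathcal B_l$ and $\mathcal B_{l+1}$ is the product of the simple reflections of one parity. Hence $w_{(l+1)}=w_{(l)}\prod s_j$, over a set of nodes of that parity containing all ascents of $w_{(l)}$ of that parity. Periodicity forces these sets to be empty. So $w_{(l)}=w_0$, which is the required non-vanishing.
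\end{proof}

\subsection{WKB estimates}
Write the terms of \eqref{oper} containing $x$ as $b_ae^{\gamma_au}p_{j_a}$, and treat the $b_a$ as independent variables. Put $e_a=h\gamma_a-d_{j_a}-1$. Let $y=-o(i)\kappa\ep x$, and write $\bar\la_i(P)=\la_i(o(i)P)$.

\begin{lem}\label{wkb}
Let $\nu=s\nu_0$ and $\delta>0$.

{\rm (i)} For $c=0$, large $s>0$ and $|\arg y|\le\pi-\delta$, the function $Q_i$ does not vanish, and uniformly in $y$
$$
\log\frac{Q_i(x)}{Q_i(0)}=\int_\R\big(\bar\la_i(e^u+ye^{\beta^2u})-\bar\la_i(e^u)\big)\,du+O(1/s).
$$

{\rm (ii)} The coefficient of a non-constant monomial $\prod b_a^{n_a}$ in $\log Q_i$ is $O(|s|^{1+\sum n_ae_a})$, as $s\to\infty$ in a sector around $\R_+$.

{\rm (iii)} Fix a non-constant monomial in $c$, and then a large $s>0$. Its coefficient in $\log Q_i(x)$ tends to zero as $y\to\infty$ with $|\arg y|\le\pi-\delta$.

{\rm (iv)} For all $\beta$ outside a countable set the following holds. For each $k$ and large $s$, the coefficients of $c_{k1},\dots,c_{kn}$ in $H_{-k}|_{\ep=0}$ are linearly independent.
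\end{lem}

\begin{proof}
Work on the line $\Im u=\pi l$, parametrized by its real part. Put $L=(|s|^h+e^u+|y|e^{\beta^2u})^{1/h}$, and conjugate by the principal grading at $L$. For $c=0$ the matrix becomes $L\mathcal A_0+O(v)$, where $v=1-|s|^h/L^h$ and $\mathcal A_0'=O(v)$. By Lemma \ref{dom}, $\mathcal A_0$ stays in a compact set of matrices with a dominant simple eigenvalue. This remains true for $s$ in a small sector.

Write $\Psi$ as $e^{-\int\varrho}$ times the sum of the dominant eigenvector and a vector $\psi$ in the complementary invariant subspace. Then $\psi$ satisfies a Riccati equation. For large $s$ its linear part contracts at rate at least $cL$ as $u$ decreases, as one sees with a Lyapunov form. So $\psi=O(v/L)$. Hence $\varrho$ is the sum of $\bar\la_i(P)$, the adiabatic connection term, and $O(v^2/L)$. The error integrates to $O(1/|s|)$. The connection term is a holomorphic one-form in $P$, so its integral does not depend on $y$. This proves (i).

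Now expand the Riccati equation in the perturbations. The relative size of the $a$th one is $\varpi_a=e^{\gamma_au}L^{-d_{j_a}-1}$. For $s$ large in terms of $\sum n_a$, the contraction beats the variation of these weights. By induction, the coefficients of $\prod b_a^{n_a}$ in $\psi$ and in $\varrho/L$ are $O(\prod\varpi_a^{n_a})$.

Put $\Lambda=|s|+|y|^\rho$. On $e^u\ge c_1\Lambda^h$ all parameters are bounded after rescaling by $\Lambda$. Subtracting finitely many terms of the formal solution leaves a uniformly integrable remainder, by the same contraction. So the term by term integral of $\varrho$ over this range contributes $O(\Lambda^{1+\sum n_ae_a})$. The remaining range contributes $O(\int L\prod\varpi_a^{n_a}du)$.

For $y=0$ the last integral has the same order, which gives (ii). For fixed $s$ and $y\to\infty$ both contributions are $o(\Lambda^{h\sum n_a\gamma_a})$, by dominated convergence. Since $\gamma_k\le k(1-\beta^2)$, we have $\Lambda^{h\gamma_k}=O(|x|^k)$. This gives (iii).

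Finally, the matrix in (iv) is, up to non-zero factors in the rows and columns, asymptotic to
$$
\Big(\int_\R e^{\gamma u}\,\frac{\partial\bar\la_i}{\partial I_j}(e^u)\,du\Big)_{i,j}\qquad\text{at } s=1,\ \gamma=\gamma_k .
$$
The integrals are defined by meromorphic continuation in $\gamma$. The residue at $\gamma=0$ is the Jacobian of the $(\omega_i,\nu)$ with respect to the $I_j$ at $\nu_0$, which is invertible. So the determinant has only countably many zeros.
\end{proof}

\subsection{The Riemann--Hilbert problem}

\begin{thm}\label{RH}
There is a constant $\kappa\ne0$ for which the modes of the oper \eqref{oper} with $\nu=s\nu_0$, $\Re s\ge0$, satisfy \eqref{graph} with the sign $+$.
\end{thm}

\begin{proof}
Let $H^\pm(s)$ be the modes of the oper at $\pm s\nu_0$. Let $\Delta_k^\pm(s)$ be the difference of the two sides of \eqref{graph}, evaluated on $H^\pm(s)$ with $\nu=s\nu_0$. Its coefficients are holomorphic near $\pm\Re s\ge0$.

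Suppose some coefficient is non-zero. Take one of least order $p$ in $\ep$, and among those one of least degree in $c$. Denote the two coefficients of this monomial again by $\Delta_k^\pm$. By \eqref{operrefl} and Proposition \ref{univ}, $\Delta^-_k=\mathbf R^{(k)}\Delta_k^+$ near $s=0$. Let $\eta_j^\pm$ be the coefficient of $c_{kj}$ in $H^\pm_{-k}|_{\ep=0}$. Then $\eta_j^-=\mathbf R^{(-k)}\eta_j^+$. By Lemma \ref{refl},
$$
\Phi_j(s)=\langle\Delta_k^\pm(s),C(q^k)\eta_j^\pm(s)\rangle
$$
is a single entire function. In each half-plane it is a polynomial in bounded functions and in meromorphic functions of order at most $1$, by Proposition \ref{est} and Lemma \ref{order}. So its Nevanlinna order is at most $1$.

Since $\beta^2<1/2$, we have $h\lceil l\beta^2\rceil-1\le l(h-1)$, that is, $h\gamma_l-1\le l(h-1-h\beta^2)$. Consider a monomial of order $p'$ in $\ep$ and degree $r$ in $c$, in the mode $H_{k'}$. By Lemma \ref{wkb}(ii), its coefficient is $O(|s|^{1-p'-r}\sigma^{-k'})$ in sectors around the real axis. Together with Proposition \ref{est}, this gives $\eta_j^\pm=O(\sigma^k)$ and $\Delta_k^\pm=O(\sigma^{-k})$ in these sectors. The complementary sectors have opening less than $\pi$. By the Phragm\'en--Lindel\"of principle, $\Phi_j$ is constant.

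If $p\ge2$, the same estimates give $\Delta^+_k=o(\sigma^{-k})$ as $s\to+\infty$. So all $\Phi_j$ vanish, and $\Delta_k^\pm=0$ by Lemma \ref{wkb}(iv). This is a contradiction.

If $p=1$, then $k=1$ and $\Delta_1^+=\kappa H-F_1^+(\nu;0)$, where $H$ is a coefficient of the oper. The argument above applies to each of the two terms separately. For $j>1$ we have $\eta^+_j=o(\sigma)$, so both pair to zero with $\eta_j^+$. Both have constant pairing with $\eta^+_1$. For $H$ this constant is non-zero, since $H\ne0$ by Lemma \ref{wkb}(i). So exactly one $\kappa$ makes $\Delta^\pm_1$ vanish, and we choose it. It is non-zero by Proposition \ref{glue}.
\end{proof}

\subsection{The zeros of the $Q$-functions}
We now fix the Perron vector of Section \ref{bethe}:
\begin{equation}\label{dens}
\mathsf m=\frac{\Gamma(\xi/h)}{\Gamma(\rho)\,\Gamma(1-1/h)}\,m .
\end{equation}

\begin{thm}\label{zeros}
The chiral equations have a solution for $s=0$ and $J_{ik}=k-\frac12$. For this solution
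$$
F_k(\tau)=\kappa^kF_k^B(0;\kappa\tau_1,\kappa^2\tau_2,\dots).
$$
\end{thm}

\begin{proof}
Normalize $\kappa\ep=1$, and take $s$ large. In Steps 1 and 2, $c=0$.

{\em Step 1: the zeros are real.} The $Q_i(x)/Q_i(0)$ are real entire functions of order less than one. By Lemma \ref{wkb}(i) their zeros satisfy $|\arg(o(i)x)|<\delta$, where we take $\delta<\min(\pi\beta^2,\pi-2\pi\beta^2)$. We use a modulus argument in the spirit of \cite{Sh}.

Suppose $Q_i(x)=0$ and $\arg(o(i)x)=\vartheta>0$. By \eqref{TQ}, the two terms on its left side have equal moduli at $x$. Factor them over conjugate pairs of zeros, counting a real zero as half a pair. A pair with arguments $\pm\vartheta'$ contributes factors proportional to $|\cosh(t+i(\vartheta\mp A))-\cos\vartheta'|$. Here $t$ is real and $A$ is $2\pi\beta^2$ or $\pi-\pi\beta^2$. The difference of their squares is
$$
4\sin\vartheta\,\sin A\,(\cosh t\cos\vartheta'-\cos\vartheta\cos A)>0,
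$$
with the same orientation for every pair. This is a contradiction.

So $Q_i$ has the form \eqref{QB} with $\tau=0$ and real $\theta_{ik}$. By \eqref{TQ}, $Z_i(\theta_{ik})=2\pi J_{ik}$ with $J_{ik}\in\mathbb Z+\frac12$. The zeros are simple, because $Z_i'>0$ and $Q_i$ divides $1+e^{iZ_i}$ there.

{\em Step 2: the large zeros.} Put $b_i=(\omega_i,\nu)/\beta^2$. Split $\bar\la_i(P)$ into $m_iP^{1/h}$ and a remainder that tends to $(\omega_i,\nu)$ at $0$ and to zero at infinity. The first part gives a Beta integral. By Lemma \ref{wkb}(i), as $y\to\infty$,
$$
\log Q_i=\frac{\pi\mathsf m_i}{\sin\pi\rho}\,y^\rho-b_i\log y+\mathrm{const}+o(1)+O(1/s).
$$
Since $\widehat K(1)\mathsf m=\mathsf m$ and $\widehat K(0)=1-\beta^2C$, it follows that $Z_i/2\pi=\mathsf m_ie^\theta-b_i+o(1)+O(1/s)$ as $\theta\to+\infty$. Both expansions may be differentiated, by Cauchy's estimates.

Let $n_i(\theta)$ count the zeros. At $y=e^{\theta/\rho}$ we have $y\partial_y\log Q_i=\mathsf k*n_i$, where $\mathsf k(\theta)$ is the derivative of $(1+e^{-\theta/\rho})^{-1}$. Comparing the two expansions gives $\mathsf k*(Z_i/2\pi-n_i)=o(1)+O(1/s)$. The oscillating term $\mathsf k*\{Z_i\}$ tends to zero. The remaining part $\lfloor Z_i/2\pi+\frac12\rfloor-n_i$ is integer valued and non-decreasing. For large $s$ it must therefore vanish eventually. So $J_{ik}=k-\frac12$ for large $k$, and the zeros solve \eqref{chiral}. By continuity the $J_{ik}$ do not depend on the large $s$.

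{\em Step 3: the sources.} Let $\tau(c)$ be the negative modes of the oper. Let $Q^B$ be the series \eqref{QB} for the deformed solution with these sources. We show that $Q=Q^B$, after normalizing the constant terms of the logarithms. We argue by induction on the order in $c$, with $s$ large in terms of this order.

At the first order where they might differ, write the difference as $Q_i|_{c=0}\cdot\delta_i(x)$. The function $\delta_i$ is meromorphic in $\C$ and vanishes at $0$. It has at most simple poles at the zeros of $Q_i$, and its residues describe displacements $\eta_{ik}$ of the $\theta_{ik}$. By Lemmas \ref{wkb}(iii) and \ref{ift}(iii), $\delta_i=O(\log|x|)$ on every ray other than the ray of zeros.

Both $Q$ and $Q^B$ satisfy \eqref{TQ}. So $Z_i'(\theta_{ik})\eta_{ik}$ is a linear combination of values of the $\delta_j$ on such rays, and $\eta_{ik}=O(k^{-1}\log k)$. Subtract from $\delta_i$ the variation of $\log Q_i$ produced by the displacements. What remains is entire of order less than one, is $o(|x|)$ on those rays, and vanishes at $0$. So it is zero. Hence $\eta$ solves the homogeneous linearized equations and tends to zero. By the argument of Lemma \ref{ift}(i), $\eta=0$.

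By Lemma \ref{wkb}(iv), the linear part of $c\mapsto\tau(c)$ is triangular with invertible diagonal blocks. So Theorem \ref{RH} gives
\begin{equation}\label{FFB}
F_k^+(s\nu_0;\tau)=\kappa^kF_k^B(s;\kappa\tau_1,\kappa^2\tau_2,\dots).
\end{equation}
This holds for each coefficient when $s$ is large enough. By analyticity it holds on the whole range of Step 2.

{\em Step 4: continuation to $s=0$.} Decrease $s$, keeping the $J_{ik}$ fixed. The solution continues locally by Lemma \ref{ift}(iii), and \eqref{FFB} persists by analyticity. Lemma \ref{ift}(ii) bounds the roots from above and controls their asymptotics. By \eqref{FFB} and Proposition \ref{est}, the sums $\sum_ke^{-\theta_{ik}/\rho}=|F^B_{i,1}(s;0)|$ stay bounded. So the roots are bounded from below as well, and the solution continues to $s=0$.

There $Z_i>0$, so all $J_{ik}$ are positive. They increase strictly and equal $k-\frac12$ for large $k$. Hence $J_{ik}=k-\frac12$ for all $k$.
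\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{end}

\subsection{Generic coupling}
Insert Theorem \ref{zeros} into Proposition \ref{glue}. The chiral equations at $s=0$ are invariant under $i\mapsto i^*$, up to the sign $o(i)o(i^*)$ of $x$, which does not depend on $i$. Put
$$
\mathsf z=o(i)o(i^*)\,c_\flat\,\kappa^2\ep^2 .
$$
After rescaling the modes, the two equations of Proposition \ref{glue} form a symmetric system. Its unique formal solution is therefore symmetric, and it is the solution in \eqref{glueB}. So the Taylor series of $E(\mu)$ is the series \eqref{glueB}, with $\mathsf z$ a constant multiple of $\mu^h$.

This constant is positive. Indeed, $\mathcal C>0$, and $\langle H_1,C(q)H_1\rangle>0$ at $\mathsf z=0$ because $H_{i,1}$ has the sign $o(i)$. By Proposition \ref{massive}, $E(\mu)=E^B(\mathsf M)$ for small $\mu$, with $\mathsf M=2\mathsf z^{\rho/2}\mathsf m$. This is proportional to $\mu^{1/(2-2\beta^2)}$. Both sides are real analytic in $\mu>0$, so they agree for all $\mu$. This proves (i) for generic $\beta$.

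\subsection{Arbitrary coupling}
Let $\beta_j\to\beta$ with $\beta_j$ generic. The bounds of Lemma \ref{ift}(ii) are locally uniform in $\beta$. So \eqref{BAE} has a solution at $\beta$ for every $\mathsf M$. By uniqueness, $E^B<0$ is continuous in $(\beta,\mathsf M)$.

Fix $\mathsf M$ and choose $\mu_j$ corresponding to it at $\beta_j$. Then $E(\mu_j;\beta_j)$ has a finite negative limit. By Proposition \ref{ham}, the $\mu_j$ stay in a compact subset of $(0,\infty)$. So $\mathbf m(\beta_j)$ has a limit point that is a Perron vector, and (i) passes to the limit. Part (ii) now follows from Proposition \ref{inteq}.

\subsection{Type $A$}
By continuity we may assume that $\beta$ is generic. Use the standard matrix units for $\bar p_{-1}$ and $p_n$. In the vector representation the eigenvalues in Lemma \ref{dom} solve $\prod_j(\la-\nu_j)=P$, and $m_i=\sin(\pi i/h)/\sin(\pi/h)$. Normalize $V_1(x)$ so that $f_0$ acts by $x$ times a matrix unit. Then $|c_\flat|=1$. Put
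$$
\mathcal I=\int_0^\infty\prod_{j=1}^h(y+\nu_1-\nu_j)^{\beta^2-1}dy .
$$
We compute the order $\ep$ term of $\E$ for $W=V_1(z)$ in two ways, as $s\to+\infty$.

By Lemma \ref{wkb}, the oper gives $H_{1,1}\sim\kappa\ep\int e^{\beta^2u}\la_1'(e^u)\,du=\kappa\ep\mathcal I$. So \eqref{bil} and \eqref{top} give $|\E|\sim\pi^{-1}\sin(\pi\beta^2)\,|\kappa\ep z|\,\mathcal I$.

In perturbation theory, the only contribution comes from applying $f_1,\dots,f_n,f_0$ in this order. Hence
$$
|\E|\sim(2\sin\pi\beta^2)^h|\ep z|\int_{\R_+^n}\Big(\sum_jt_j\Big)^{-\beta^2}\prod_{j=1}^nt_j^{-\beta^2}e^{-(\nu_1-\nu_{j+1})t_j}\,dt_j .
$$
Write the first factor of the integrand as a Laplace integral. The integral becomes $\Gamma(1-\beta^2)^{h-1}\mathcal I/\Gamma(\beta^2)$.

Comparing the two results gives $|\kappa|=(2\sin(\pi\beta^2)\Gamma(1-\beta^2))^h$. Therefore
$$
\mathsf z=|\kappa|^2\Big(\frac\mu{4\sin\pi\beta^2}\Big)^h=\Big(\frac{\pi\mu\,\Gamma(1-\beta^2)}{\Gamma(\beta^2)}\Big)^h .
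$$
Together with $\mathsf M=2\mathsf z^{\rho/2}\mathsf m$ and \eqref{dens}, this is (iii).\qed

\begin{thebibliography}{FKSZ}
\bibitem[AD]{AD} P. Adamopoulou and C. Dunning, {\em Bethe ansatz equations for the classical $A_n^{(1)}$ affine Toda field theories}, J. Phys. A {\bf 47} (2014), 205205.
\bibitem[Av]{Av} A. Avila, {\em Convergence of an exact quantization scheme}, Comm. Math. Phys. {\bf 249} (2004), 305--318.
\bibitem[BHK]{BHK} V. Bazhanov, A. Hibberd and S. Khoroshkin, {\em Integrable structure of $W_3$ conformal field theory, quantum Boussinesq theory and boundary affine Toda theory}, Nucl. Phys. B {\bf 622} (2002), 475--547.
\bibitem[BLZ1]{BLZ5} V. Bazhanov, S. Lukyanov and A. Zamolodchikov, {\em Integrable quantum field theories in finite volume: excited state energies}, Nucl. Phys. B {\bf 489} (1997), 487--531.
\bibitem[BLZ2]{BLZ4} V. Bazhanov, S. Lukyanov and A. Zamolodchikov, {\em Spectral determinants for Schr\"odinger equation and $Q$-operators of conformal field theory}, J. Stat. Phys. {\bf 102} (2001), 567--576.
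\bibitem[BMW]{BMW} R. Bauerschmidt, S. Mason and C. Webb, {\em Twisted Dirac operators and fractional correlations of the massless sine-Gordon model at the free fermion point}, arXiv:2508.14806.
\bibitem[CM]{CM} R. Conti and D. Masoero, {\em On solutions of the Bethe Ansatz for the quantum KdV model}, arXiv:2112.14625.
\bibitem[CP]{CP} V. Chari and A. Pressley, {\em Minimal affinizations of representations of quantum groups: the simply laced case}, J. Algebra {\bf 184} (1996), 1--30.
\bibitem[DT]{DT} P. Dorey and R. Tateo, {\em Anharmonic oscillators, the thermodynamic Bethe ansatz, and nonlinear integral equations}, J. Phys. A {\bf 32} (1999), L419--L425.
\bibitem[DV1]{DV1} C. Destri and H. de Vega, {\em New exact results in affine Toda field theories: free energy and wave-function renormalizations}, Nucl. Phys. B {\bf 358} (1991), 251--294.
\bibitem[DV2]{DV2} C. Destri and H. de Vega, {\em Unified approach to thermodynamic Bethe Ansatz and finite size corrections for lattice models and field theories}, Nucl. Phys. B {\bf 438} (1995), 413--454.
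\bibitem[Fa]{Fa} V. Fateev, {\em The exact relations between the coupling constants and the masses of particles for the integrable perturbed conformal field theories}, Phys. Lett. B {\bf 324} (1994), 45--51.
\bibitem[FF1]{FF1} B. Feigin and E. Frenkel, {\em Integrals of motion and quantum groups}, Lecture Notes in Math. {\bf 1620}, Springer, 1996, 349--418.
\bibitem[FF2]{FF2} B. Feigin and E. Frenkel, {\em Quantization of soliton systems and Langlands duality}, arXiv:0705.2486.
\bibitem[FH1]{FH1} E. Frenkel and D. Hernandez, {\em Baxter's relations and spectra of quantum integrable models}, Duke Math. J. {\bf 164} (2015), 2407--2460.
\bibitem[FH2]{FH2} E. Frenkel and D. Hernandez, {\em Spectra of quantum KdV Hamiltonians, Langlands duality, and affine opers}, arXiv:1606.05301.
\bibitem[FKSZ]{FKSZ} E. Frenkel, P. Koroteev, D. Sage and A. Zeitlin, {\em $q$-opers, $QQ$-systems, and Bethe Ansatz}, J. Eur. Math. Soc. {\bf 26} (2024), 355--405.
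\bibitem[FM]{FM} E. Frenkel and E. Mukhin, {\em Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. {\bf 216} (2001), 23--57.
\bibitem[FR]{FR} E. Frenkel and N. Reshetikhin, {\em The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal W$-algebras}, Contemp. Math. {\bf 248} (1999), 163--205.
\bibitem[H]{H} D. Hernandez, {\em On minimal affinizations of representations of quantum groups}, Comm. Math. Phys. {\bf 276} (2007), 221--259.
\bibitem[IL]{IL} K. Ito and C. Locke, {\em ODE/IM correspondence and Bethe ansatz for affine Toda field equations}, Nucl. Phys. B {\bf 896} (2015), 763--778.
\bibitem[Ka]{Ka} T. Kato, {\em Perturbation theory for linear operators}, Springer, 1976.
\bibitem[KBP]{KBP} A. Kl\"umper, M. Batchelor and P. Pearce, {\em Central charges of the 6- and 19-vertex models with twisted boundary conditions}, J. Phys. A {\bf 24} (1991), 3111--3133.
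\bibitem[Li]{Li} E. Lieb, {\em Two theorems on the Hubbard model}, Phys. Rev. Lett. {\bf 62} (1989), 1201--1204.
\bibitem[Lu]{Lu} S. Lukyanov, {\em Critical values of the Yang--Yang functional in the quantum sine-Gordon model}, arXiv:1105.2836.
\bibitem[Lus]{Lus} G. Lusztig, {\em Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[LZ]{LZ} S. Lukyanov and A. Zamolodchikov, {\em Quantum sine(h)-Gordon model and classical integrable equations}, JHEP {\bf 07} (2010), 008.
\bibitem[MRV]{MRV} D. Masoero, A. Raimondo and D. Valeri, {\em Bethe Ansatz and the spectral theory of affine Lie algebra-valued connections I. The simply-laced case}, Comm. Math. Phys. {\bf 344} (2016), 719--750.
\bibitem[MT]{MT} C. Meneghelli and J. Teschner, {\em Integrable light-cone lattice discretizations from the universal $R$-matrix}, arXiv:1504.04572.
\bibitem[Ry]{Ry} L. Rybnikov, {\em Centralizers of certain quadratic elements in Poisson--Lie algebras and the method of translation of invariants}, Russian Math. Surveys {\bf 60} (2005), 367--369.
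\bibitem[Sc]{Sc} H. Schaefer, {\em Topological vector spaces}, Springer, 1971.
\bibitem[Sh]{Sh} K. Shin, {\em On the reality of the eigenvalues for a class of $PT$-symmetric oscillators}, Comm. Math. Phys. {\bf 229} (2002), 543--564.
\bibitem[TL]{TL} V. Toledano Laredo, {\em Integrating unitary representations of infinite-dimensional Lie groups}, J. Funct. Anal. {\bf 161} (1999), 478--508; and {\em Fusion of positive energy representations of $LSpin_{2n}$}, thesis, Cambridge, 1997.
\bibitem[Za]{Za} Al. Zamolodchikov, {\em Mass scale in the sine-Gordon model and its reductions}, Int. J. Mod. Phys. A {\bf 10} (1995), 1125--1150.
\bibitem[ZJ]{ZJ} P. Zinn-Justin, {\em Nonlinear integral equations for complex affine Toda models associated with simply laced Lie algebras}, J. Phys. A {\bf 31} (1998), 6747--6770.
\end{thebibliography}

\end{document}
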